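\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Ha}{\mathcal{H}^\alpha}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\osc}{osc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\title[H\"ormander Calculus for the Stokes Operator]{H\"ormander Functional Calculus for the Stokes Operator on Lipschitz Domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a H\"ormander spectral multiplier theorem for the Stokes operator with no-slip boundary condition on an arbitrary bounded Lipschitz domain in $\R^d$.
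For $d\le3$ it holds on the solenoidal fields in $L^p$ for every $\frac32\le p<\infty$, and the Stokes semigroup is also bounded analytic on the bounded solenoidal fields.
On three-dimensional Lipschitz domains, even analyticity had been known only for $p$ in a neighbourhood of $[\frac32,3]$.
For $d\ge4$ we raise the upper exponent from $\frac{2d}{d-1}$ to $\frac{2d}{d-3}$.
The calculus is $R$-bounded, and its order $d|\frac1p-\frac12|+\frac12$ is the one known under Gaussian bounds, although such bounds fail here.
The new tool is a Poisson estimate for the resolvent, with a kernel concentrated in a boundary layer, which stays valid as the parameter approaches the spectrum.
\end{abstract}

\maketitle

\section{Introduction}\label{Sec Intro}

Fix $\omega\in C_c^\infty(\frac12,2)$ with $\sum_{j\in\Z}\omega(2^{-j}t)=1$ for $t>0$.
By H\"ormander's theorem \cite{Ho}, a function $m$ on $(0,\infty)$ defines a bounded operator $m(-\Delta)$ on $L^p(\R^d)$, $1<p<\infty$, as soon as
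\begin{equation}\label{Equ Hor}
\|m\|_{\Ha}=\sup_{j\in\Z}\|\omega\, m(2^j\cdot)\|_{W^\alpha_2(\R)}<\infty
\end{equation}
for some $\alpha>\frac d2$.
For self-adjoint operators with Gaussian heat kernel bounds, such as the Dirichlet Laplacian of a Lipschitz domain, the same is true for $\alpha>d|\frac1p-\frac12|+\frac12$, see \cite{DOS,Bl,KU1}.
Kriegler \cite{Kr} showed that Gaussian decay can be traded for a Poisson bound, provided that this bound holds for complex times and deteriorates only like a power near the imaginary axis.
Such a bound yields $R$-bounds, and these yield the calculus.

We carry this idea over to the Stokes operator $A$ on a bounded Lipschitz domain $\Omega\subset\R^d$.
Its resolvent $u=(\lambda+A)^{-1}f$ is given by
\begin{equation}\label{Equ Stokes}
\lambda u-\Delta u+\nabla\Pi=f,\quad \dive u=0\quad\text{in }\Omega,\qquad u=0\quad\text{on }\partial\Omega .
\end{equation}
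Because of the pressure $\Pi$, the semigroup kernel has neither Gaussian nor Poisson bounds, as these would make the Helmholtz projection $\PP$ bounded on $L^1$.
A multiplier theorem is available for Hodge boundary conditions \cite{KU2}, but for the no-slip condition we know of none, even on smooth domains.
On Lipschitz domains there is a more basic problem, namely to decide for which $p$ the estimate
\begin{equation}\label{Equ Resolvent}
|\lambda|\,\|u\|_p\le C_\theta\|f\|_p\qquad(|\arg\lambda|\le\theta<\pi)
\end{equation}
holds for all $f$ in the space $L^p_\sigma$ of solenoidal fields.

On smooth domains, \eqref{Equ Resolvent} is classical for $1<p<\infty$ \cite{Gi}, and the case $p=\infty$ is due to Abe, Giga and Hieber \cite{AG,AGH}.
On Lipschitz domains, Shen \cite{Sh} proved it for $d\ge3$ and $p$ in a neighbourhood of $[\frac{2d}{d+1},\frac{2d}{d-1}]$, which for $d=3$ confirmed a conjecture of Taylor \cite{Ta}.
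The $H^\infty$ calculus and maximal regularity are known in the same range \cite{KW,To,GT}.
Geng and Shen \cite{GS1,GS2} reached all $1<p\le\infty$ on $C^1$ domains, and $p=\infty$ on planar Lipschitz domains.
Deuring \cite{De} found that $L^p$ resolvent estimates can break down at conical points in $\R^3$.
For this reason large exponents have been regarded as out of reach on three-dimensional Lipschitz domains, and the $C^1$ hypothesis as sharp.

We show that for large $p$ the only obstruction in dimension three is the unboundedness of $\PP$, and that it disappears for solenoidal data (compare Remark \ref{Rem Deuring}).
Our results hold on every bounded Lipschitz domain.
\begin{enumerate}
\item If $d\le3$, then \eqref{Equ Resolvent} holds for all $\frac32\le p\le\infty$.
\item If $d\ge4$, then \eqref{Equ Resolvent} holds for $\max(\frac32,\frac{2d}{d+3})\le p\le\frac{2d}{d-3}$.
\item For all finite $p$ in these ranges, $A$ has an $R$-bounded $\Ha$ calculus on $L^p_\sigma$ whenever $\alpha>d|\frac1p-\frac12|+\frac12$.
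\end{enumerate}

The proof compares $A$ with the Laplacian of $\R^d$, as was done on the half-space in \cite{DHP}.
The difference of the resolvents turns out to satisfy a Poisson estimate of the dimension $d-1$ of the boundary.
As in \cite{Kr}, the rate at which this estimate blows up near the spectrum determines the order of the calculus.
That the harmonic pressure is controlled through a Neumann problem goes back to \cite{AG}, and \cite{GS2} uses it in $L^q$ averages above a certain scale.
Here we stay in $L^2$.
We bound the pressure by weighted averages over the boundary layer alone, and the thinness of this layer allows us to absorb it in the energy inequality.
The weighted Neumann estimate which we need is a variant of the one of Dahlberg and Kenig \cite{DK}, and we derive it by Savar\'e's translation argument \cite{Sa}.
Averaging over the spectral parameter, in the manner of Kato \cite{Ka}, saves half a derivative.

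Section \ref{Sec Prelim} collects the background.
Section \ref{Sec Main} contains the Poisson estimate, Theorem \ref{Thm Main}, and its consequences, Corollaries \ref{Cor Linfty} and \ref{Cor Hor}.
These are applied in Section \ref{Sec Examples}.
The proofs of three lemmas are postponed to Section \ref{Sec Proofs}.

\section{Preliminaries}\label{Sec Prelim}

A family $\tau$ of operators on a subspace of $L^p$ is $R$-bounded if
\[
\Big\|\Big(\sum_k|T_kf_k|^2\Big)^{\frac12}\Big\|_p\le C\Big\|\Big(\sum_k|f_k|^2\Big)^{\frac12}\Big\|_p
\]
for all finite choices of $T_k\in\tau$ and of $f_k$ in that subspace.
An operator $B$ has an $R$-bounded $\Ha$ calculus if $\{m(B):\|m\|_{\Ha}\le1\}$ is $R$-bounded.

\begin{prop}\label{Prop Laplace}
For $2<p<\infty$ and $\alpha>d(\frac12-\frac1p)+\frac12$, the operator $-\Delta$ has an $R$-bounded $\Ha$ calculus on $L^p(\R^d)$.
\end{prop}

\begin{proof}
We use \cite[Proposition 2.1]{Kr}.
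It states that an operator $B$ on $L^p$ which is sectorial of every angle and has a bounded $H^\infty$ calculus has an $R$-bounded $\Ha$ calculus for $\alpha>a+\frac12$, if the sets $\{\exp(-e^{i\theta}2^ktB):k\in\Z\}$, $t>0$, have $R$-bound $\lesssim(\cos\theta)^{-a}$.
The modulus of the kernel of $e^{z\Delta}$ is a Gaussian of mass $(\cos\arg z)^{-d/2}$.
By the Fefferman--Stein inequality, $a=\frac d2$ is admissible on every $L^{p_0}$, $1<p_0<\infty$.
On $L^2$ the $R$-bound is $1$.
Interpolate and let $p_0\to\infty$.
\end{proof}

Throughout, $\Omega\subset\R^d$, $d\ge2$, is a bounded connected Lipschitz domain.
We write $\Omega(x,R)=\Omega\cap B(x,R)$ and $\delta(x)=\dist(x,\partial\Omega)$ for $x\in\R^d$.
Vector fields on $\Omega$ are extended by zero.
Constants may depend on $\Omega$ and on the exponents, but they do not change when $\Omega$ is dilated.
The following three facts are standard.

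\smallskip
\noindent(G1) We have $|\{\delta<t\}\cap B(x,R)|\lesssim tR^{d-1}$ for all $x\in\R^d$ and $t,R>0$.
Moreover $|\Omega(y,R)|\gtrsim R^d$ for $y\in\Omega$ and $R\le100\diam\Omega$.

\smallskip
\noindent(G2) There is $C_0\ge1$ such that each nonempty $\Omega(x,R)$ lies in a domain $O\subset\Omega(x,C_0R)$ with the following properties.
The Poincar\'e inequality holds on $O$ with constant $\lesssim R$.
For $1<s<\infty$, each $g\in L^s(O)$ of mean zero equals $\dive b$ for some $b\in W^{1,s}_0(O)$ with $\|\nabla b\|_s\lesssim\|g\|_s$.
(Take for $O$ a ball, a piece of a graph domain, or $\Omega$ itself, and use Bogovski\u\i's operator \cite[Section III.3]{Ga}.)

\smallskip
\noindent(G3) There are $\gamma,c_0\in(0,1)$ with the following property.
Let $z\in\partial\Omega$, $S\le\diam\Omega$ and $\phi\in H^1(\Omega)$.
If $\int_\Omega\nabla\phi\cdot\nabla\varphi=0$ for all $\varphi\in H^1(\Omega)$ supported in $B(z,S)$, then
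\[
\osc_{\Omega(z,R)}\phi\lesssim(R/S)^\gamma S^{1-\frac d2}\|\nabla\phi\|_{L^2(\Omega)}\qquad(R\le c_0S).
\]
(Flatten the boundary, reflect, and apply the De Giorgi--Nash theorem.)

\smallskip
We fix $N=d-1+\gamma$.
Dyadic summation of (G1) gives
\begin{equation}\label{Equ Volume}
\int_{\R^d}\Big(1+\frac{|x-y|}{R}\Big)^{-N}e^{-\delta(y)/t}\,dy\lesssim tR^{d-1}\qquad(x\in\R^d,\ t,R>0).
\end{equation}

Let $C^\infty_{c,\sigma}$ be the space of divergence-free test fields on $\Omega$.
Its closure in $L^p$, $1<p<\infty$, is $L^p_\sigma$, and its closure in $L^\infty$ is $C_{0,\sigma}$.
For $2\le p<\infty$ one has $L^p_\sigma=L^p\cap L^2_\sigma$ \cite[Section III.2]{Ga}, and we put $L^\infty_\sigma=L^\infty\cap L^2_\sigma$.
Fields in $L^2_\sigma$ are orthogonal to $\nabla H^1(\Omega)$.
The orthogonal projection $\PP$ onto $L^2_\sigma$ is bounded on $L^p$ for $p$ in a neighbourhood of $[\frac32,3]$ \cite{FMM,Mi}.

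The Stokes operator $A$ is the positive self-adjoint operator on $L^2_\sigma$ defined by the Dirichlet form on $V=\{u\in H^1_0(\Omega;\C^d):\dive u=0\}$.
For $f\in L^2_\sigma$, $\lambda\notin(-\infty,0]$ and $u=(\lambda+A)^{-1}f$, there is $\Pi\in L^2(\Omega)$ with
\begin{equation}\label{Equ Weak}
\int_\Omega\big(\lambda u\cdot Y+\nabla u:\nabla Y-\Pi\dive Y\big)=\int_\Omega f\cdot Y\qquad(Y\in H^1_0).
\end{equation}
Since $\dive f=0$, the pressure is harmonic.
The only regularity result for the Stokes system which we use concerns the stationary problem.

\begin{prop}[\cite{BS} for $d=3$, \cite{GK,MW} in general]\label{Prop Stationary}
There is $q>2$, with $q>\frac{2d}{d-1}$ if $d\ge3$, such that the following holds.
If $U\in V$ solves $-\Delta U+\nabla\Pi=\dive F$ with $F\in L^q(\Omega)$, then $\|\nabla U\|_q\lesssim\|F\|_q$.
\end{prop}

By interpolation we may decrease $q$, so we assume $\frac1q>\frac12-\frac1d$.
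We put
\[
r_\Omega=\infty\quad\text{if }d\le3,\qquad r_\Omega=\frac{dq}{d-q}>\frac{2d}{d-3}\quad\text{if }d\ge4 .
\]
On a ball we then have $H^1\subset L^q$ and $H^2\subset W^{1,q}\subset L^{r_\Omega}$.

\section{The Main Theorem}\label{Sec Main}

For $f\in L^2_\sigma$ and $\lambda\notin(-\infty,0]$ we consider on $\Omega$ the difference
\[
K_\lambda f=\lambda(\lambda+A)^{-1}f-\lambda(\lambda-\Delta)^{-1}f,
\]
where $\Delta$ is the Laplacian of $\R^d$.
For $x\in\R^d$ and $\rho>0$, let $[g]_{r,\rho}(x)=\rho^{-d/r}\|g\|_{L^r(\Omega(x,\rho))}$.
With $D=\rho+\delta(x)$, we define the Poisson average
\[
Q_\rho g(x)=\frac\rho D\bigg(\int_\Omega\frac{D^\gamma}{(D+|x-y|)^{d-1+\gamma}}\,\frac{e^{-\delta(y)/\rho}}{\rho}\,|g(y)|^2\,dy\bigg)^{\frac12}.
\]
For $0<\eps\le1$ we set
\[
\Lambda_\eps=\{\lambda:\tfrac15\le|\lambda|\le5,\ \cos(\tfrac12\arg\lambda)\ge\eps\},\qquad
\kappa(\eps)=C_1\eps^{-1}(1+|\log\eps|)^2 .
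\]
The constant $C_1\ge300$ is fixed in the proof of Lemma \ref{Lem Weighted}.
Note that
\begin{equation}\label{Equ Segment}
-s-it\in\Lambda_{|t|/10}\qquad(\tfrac14\le s\le4,\ 0<|t|\le1),
\end{equation}
and that, as one sees by taking the real part after multiplication by $\lambda^{-1/2}$,
\begin{equation}\label{Equ Coercive}
|\lambda a+b|\ge\tfrac\eps5(a+b)\qquad(\lambda\in\Lambda_\eps,\ a,b\ge0).
\end{equation}

\begin{thm}\label{Thm Main}
Let $2\le r\le r_\Omega$, $\ell>0$, $0<\eps\le1$, $\kappa=\kappa(\eps)$ and $\rho=\kappa\ell$.
Then the following hold for all $f\in L^2_\sigma$ and $x\in\R^d$.
\begin{enumerate}
\item If $\ell^2\lambda\in\Lambda_\eps$, then
\[
[K_\lambda f]_{r,\rho}(x)\lesssim\eps^{-1}\kappa^{d(\frac12-\frac1r)}Q_\rho f(x).
\]
\item If $10\eps\le|t|\le1$, then
\[
\bigg(\int_{1/4}^4[K_{-(s+it)/\ell^2}f]_{r,\rho}(x)^2\,ds\bigg)^{\frac12}\lesssim\kappa^{\frac12+d(\frac12-\frac1r)}Q_\rho f(x).
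\]
\end{enumerate}
\end{thm}

The proof rests on three lemmas, which are proved in Section \ref{Sec Proofs}.
In them, $f\in L^2_\sigma$, $\frac15\le|\lambda|\le5$, and $(u,\Pi)$ is as in \eqref{Equ Weak}.
We write $v=(\lambda-\Delta)^{-1}f$, $h^2=|u|^2+|\nabla u|^2+|f|^2$ and
\[
H(x,R)^2=\int_{\Omega\cap\{\delta<C_0+3\}}\Big(1+\frac{|x-y|}{R}\Big)^{-N}h(y)^2\,dy .
\]
So $H$ sees only a boundary layer of fixed width.

\begin{lem}\label{Lem Pressure}
Let $x\in\R^d$ and $R\ge\max(1,\delta(x))$. Then
\begin{equation}\label{Equ Osc}
\inf_{c\in\C}\int_{\Omega(x,R)}|\Pi-c|^2\lesssim R\,H(x,R)^2 .
\end{equation}
If also $R\le6\diam\Omega$, there is $c\in\C$ such that for $1\le t\le4R$
\begin{align}
\int_{\Omega(x,R)\cap\{\delta<t\}}|\Pi-c|^2&\lesssim t\log^2(2R)\,H(x,R)^2,\label{Equ P1}\\
\int_{\Omega(x,R)\cap\{t/2\le\delta<t\}}|\nabla\Pi|^2&\lesssim t^{-1}H(x,R)^2.\label{Equ P2}
\end{align}
\end{lem}

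\begin{lem}\label{Lem Weighted}
Let $\rho=\kappa(\eps)$, $R\ge\rho$ and $z\in\R^d$. Put
\begin{gather*}
W(y)=\Big(1+\frac{|y-z|}R\Big)^{-N}e^{-\delta(y)/\rho},\\
I=\int_\Omega W|f|^2,\qquad E_\lambda=\int_\Omega Wh^2+\int_{\R^d}W|v|^2 .
\end{gather*}
Then $E_\lambda\lesssim\eps^{-2}I$ for $\lambda\in\Lambda_\eps$, and $\int_{1/4}^4E_{-s-it}\,ds\lesssim\kappa(\eps)I$ for $10\eps\le|t|\le1$.
\end{lem}

\begin{lem}\label{Lem Local}
For $x\in\R^d$ and $2\le r\le r_\Omega$ we have $\|u\|_{L^r(\Omega(x,1))}\lesssim\|h\|_{L^2(\Omega(x,2C_0))}$.
\end{lem}

\begin{proof}[Proof of Theorem \ref{Thm Main}]
After a dilation we have $\ell=1$ and $\rho=\kappa$.
Let $D=\rho+\delta(x)$, and take $z=x$ and $R=D$ in Lemma \ref{Lem Weighted}.
Then $Q_\rho f(x)=\rho^{-d/2}(\rho/D)^{(d+1)/2}I^{1/2}$.
By that lemma and \eqref{Equ Segment}, both assertions follow from
\begin{equation}\label{Equ Claim}
\|u-v\|_{L^r(\Omega(x,\rho))}\lesssim(\rho/D)^{\frac{d+1}2}E_\lambda^{\frac12}\qquad(\lambda\in\Lambda_\eps).
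\end{equation}
We shall use the interior estimate
\begin{equation}\label{Equ Interior}
\|U\|_{L^r(B(y,1))}\lesssim\|U\|_{L^2(B(y,2))}+\|\Delta U\|_{L^2(B(y,2))} .
\end{equation}

Suppose first that $\delta(x)\le10\rho$.
Then $D\approx\rho$, and $W\approx1$ on $B(x,4C_0\rho)$.
Cover $B(x,\rho)$ by unit balls with bounded overlap.
On each ball apply Lemma \ref{Lem Local} to $u$ and \eqref{Equ Interior} to $v$, where $\Delta v=\lambda v-f$.
Since $\ell^2\subset\ell^r$, summation gives \eqref{Equ Claim}.

Now let $\delta(x)>10\rho$.
We may assume $x\in\Omega$, for otherwise $\Omega(x,\rho)$ is empty.
Put $B'=B(x,\delta(x)/2)$.
As $\Pi$ is harmonic, \eqref{Equ Osc} gives
\begin{equation}\label{Equ Gradient}
\sup_{B'}|\nabla\Pi|\lesssim D^{-\frac{d+1}2}H(x,D)\lesssim D^{-\frac{d+1}2}E_\lambda^{\frac12}.
\end{equation}
Hence $\|\nabla\Pi\|_{L^r(B(x,\rho))}$ is bounded by the right hand side of \eqref{Equ Claim}.
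It remains to treat $U=u-v+\lambda^{-1}\nabla\Pi$, which solves $\lambda U-\Delta U=0$ in $\Omega$.
By \eqref{Equ Gradient}, and since $W\gtrsim e^{-2\delta(x)/\rho}$ on $B'$, we have $\|U\|_{L^2(B')}\lesssim e^{\delta(x)/\rho}E_\lambda^{1/2}$.
Testing the equation with $\eta^2\bar U$ for a cutoff $\eta$ and using \eqref{Equ Coercive}, we obtain
\[
\|U\|_{L^2(B(x,s))}\le\frac{10}{\eps\tau}\|U\|_{L^2(B(x,s+\tau))}\qquad(s+\tau\le\delta(x)/2).
\]
For $\tau=\rho/10$ the factor is at most $e^{-1}$.
Starting from $s=2\rho$, we can iterate at least $5\delta(x)/\rho-21$ times.
Thus $\|U\|_{L^2(B(x,2\rho))}\lesssim e^{-4\delta(x)/\rho}E_\lambda^{1/2}$.
Summing \eqref{Equ Interior} over unit balls as before, we arrive at \eqref{Equ Claim}.
\end{proof}

\begin{cor}\label{Cor Linfty}
Let $d\le3$, $\lambda\notin(-\infty,0]$ and $\eps=\cos(\frac12\arg\lambda)$. Then
\[
|\lambda|\,\|(\lambda+A)^{-1}f\|_\infty\lesssim\eps^{-1-\frac d2}(1+|\log\eps|)^d\,\|f\|_\infty\qquad(f\in L^\infty_\sigma).
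\]
Consequently, the Stokes semigroup is bounded analytic of angle $\frac\pi2$ on $L^\infty_\sigma$, and it is strongly continuous on $C_{0,\sigma}$.
\end{cor}

\begin{proof}
By \eqref{Equ Volume}, $Q_\rho f\lesssim\|f\|_\infty$.
So Theorem \ref{Thm Main}(1) with $r=\infty$ and $\ell=|\lambda|^{-1/2}$ gives the bound for $K_\lambda f$.
Write $(\lambda-\Delta)^{-1}$ as the Laplace transform of $e^{z\Delta}$ along the ray $\arg z=-\frac12\arg\lambda$.
This shows that $\lambda(\lambda-\Delta)^{-1}$ has norm at most $\eps^{-1-d/2}$ on $L^\infty$, and the estimate follows.

By Proposition \ref{Prop Stationary}, the resolvent maps $L^2_\sigma$ into the divergence-free fields in $W^{1,q}_0$.
In that space $C^\infty_{c,\sigma}$ is dense \cite[Section III.4]{Ga}, and $q>d$.
Hence the resolvent leaves $C_{0,\sigma}$ invariant.
The part of $A$ in $C_{0,\sigma}$ is densely defined, because its domain contains $C^\infty_{c,\sigma}$.
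\end{proof}

\begin{cor}\label{Cor Hor}
Let $2\le p<r_\Omega$, or let $r_\Omega'<p<2$ and suppose that $\PP$ is bounded on $L^p$.
Then $A$ has an $R$-bounded $\Ha$ calculus on $L^p_\sigma$ for every $\alpha>d|\frac1p-\frac12|+\frac12$.
\end{cor}

\begin{proof}
The case $p=2$ is the spectral theorem.
The case $p<2$ follows from the case $p>2$ by taking the adjoints of the operators $m(A)\PP$.
So let $2<p<r_\Omega$, and choose $r\in(p,r_\Omega)$ with $\alpha>\beta:=\frac12+d(\frac12-\frac1r)$.

\emph{Step 1: a Hardy inequality.} We claim that, uniformly in $\rho_0>0$,
\begin{equation}\label{Equ Hardy}
\Big\|\sum_{j\in\Z}Q_{2^j\rho_0}g\Big\|_{L^p(\R^d)}\lesssim\|g\|_p .
\end{equation}
By dilation let $\rho_0=1$, and put $Z_i=\{2^i\le\delta<2^{i+1}\}$.
For $\rho=2^j$ and $x\in Z_i$ we have $D\approx2^{\max(i,j)}$.
By \eqref{Equ Volume}, the kernel $D^\gamma(D+|x-y|)^{-N}$ has integral $\lesssim2^k$ over $y\in Z_k$ and $\lesssim2^i$ over $x\in Z_i$.
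Schur's test on $L^{p/2}$ therefore gives
\[
\|Q_{2^j}(g1_{Z_k})\|_{L^p(Z_i)}\lesssim a_{i-j}\,b_{k-j}\,\|g\|_{L^p(Z_k)},
\]
where $a_n=\min(1,2^{-n})2^{n/p}$ and $b_n=2^{n(\frac12-\frac1p)}\exp(-2^{n-1})$.
Both sequences are summable, because $2<p<\infty$.
Young's inequality on $\ell^p(\Z)$ yields \eqref{Equ Hardy}.

\emph{Step 2: a single scale.}
Let $F\in C_c^\infty(\frac12,2)$ with $\|F\|_{W^\alpha_2}\le1$.
Choose $\vartheta\in C_c^\infty(\frac14,4)$ equal to $1$ on $[\frac13,3]$, and $\chi_0\in C_c^\infty(-1,1)$ equal to $1$ near $0$.
We use the almost analytic extension (compare \cite{Da})
\[
\tilde F(s+it)=\vartheta(s)\chi_0(t)F_t(s),\qquad F_t(s)=\frac1{2\pi}\int_\R\hat F(\xi)e^{is\xi}e^{-t\xi}\chi_0(t\xi)\,d\xi .
\]
The function $(\partial_s+i\partial_t)F_t$ has Fourier transform $i\xi e^{-t\xi}\chi_0'(t\xi)\hat F(\xi)$, which is supported in $|\xi|\approx|t|^{-1}$.
Moreover, $F_t$ is the convolution of $F$ with a Schwartz function at scale $|t|$, so it is $O(|t|^M)$ on the support of $\vartheta'$ for every $M$.
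Hence $\|\bar\partial\tilde F(\cdot+it)\|_{L^2(\R)}\lesssim|t|^{\alpha-1}$.
The Cauchy--Pompeiu formula gives, with $\zeta=s+it$,
\[
F(\ell^2A)f-F(-\ell^2\Delta)f=-\frac1\pi\iint\bar\partial\tilde F(\zeta)\,\zeta^{-1}K_{-\zeta/\ell^2}f\,ds\,dt\quad\text{on }\Omega .
\]
For $n\ge0$, let $T_n(F,\ell)f$ be the part of this integral where $2^{-n-1}<|t|\le2^{-n}$, and put $\kappa_n=\kappa(2^{-n}/20)$.
The Cauchy--Schwarz inequality in $s$ and Theorem \ref{Thm Main}(2) show that
\begin{equation}\label{Equ Single}
[T_n(F,\ell)f]_{r,\rho}\lesssim2^{-n\alpha}\kappa_n^\beta\,Q_\rho f,\qquad\rho=\kappa_n\ell .
\end{equation}

\emph{Step 3: summation.}
Take finitely many $m_k$ with $\|m_k\|_{\Ha}\le1$ and $f_k\in L^p_\sigma$, and put $g=(\sum_k|f_k|^2)^{1/2}$.
By Proposition \ref{Prop Laplace}, it suffices to prove
\begin{equation}\label{Equ Goal}
\Big\|\Big(\sum_k|m_k(A)f_k-m_k(-\Delta)f_k|^2\Big)^{\frac12}\Big\|_{L^p(\Omega)}\lesssim\|g\|_p .
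\end{equation}
Write $m_k=\sum_jF_{k,j}(2^{-j}\cdot)$ with $F_{k,j}=\omega\,m_k(2^j\cdot)$.
Truncating this sum and mollifying its terms produces multipliers which converge boundedly and pointwise.
By the spectral theorem and Fatou's lemma, we may thus assume that the $F_{k,j}$ are smooth and that only finitely many are nonzero.

Put $G_{j,n}=(\sum_k|T_n(F_{k,j},2^{-j/2})f_k|^2)^{1/2}$ and $\rho_{j,n}=\kappa_n2^{-j/2}$.
Since $r\ge2$, Minkowski's inequality and \eqref{Equ Single} give
\[
[G_{j,n}]_{r,\rho_{j,n}}\lesssim2^{-n\alpha}\kappa_n^\beta\,Q_{\rho_{j,n}}g .
\]
Let $0\le\varphi\in L^{p'}(\Omega)$, and let $\mathcal M$ be the Hardy--Littlewood maximal operator.
We average over balls of radius $\rho_{j,n}$ and apply H\"older's inequality on each of them. This gives
\[
\sum_{j,n}\int_\Omega G_{j,n}\varphi\lesssim\sum_n2^{-n\alpha}\kappa_n^\beta\int_{\R^d}\Big(\sum_jQ_{\rho_{j,n}}g\Big)\mathcal M(\varphi^{r'})^{\frac1{r'}}\lesssim\|g\|_p\|\varphi\|_{p'} .
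\]
In the last step we used \eqref{Equ Hardy} for even and odd $j$ separately, together with $p'>r'$ and $\alpha>\beta$.
This proves \eqref{Equ Goal}.
\end{proof}

\begin{rem}\label{Rem Deuring}
It is essential that $f$ be solenoidal.
Suppose that \eqref{Equ Resolvent} holds for the solution $u=(\lambda+A)^{-1}\PP f$ of \eqref{Equ Stokes} with arbitrary $f\in L^p\cap L^2$.
Letting $\lambda\to\infty$ shows that $\PP$ is bounded on $L^p$.
For each $p\notin[\frac32,3]$ this fails on some Lipschitz domain in $\R^3$ \cite{FMM}.
The estimate for arbitrary data is invariant under $p\mapsto p'$.
The estimate on $L^p_\sigma$ need not be, once $\PP$ is unbounded.
Thus a counterexample for arbitrary data, or for $p$ near $1$, says nothing about $L^p_\sigma$ with large $p$.
By Corollaries \ref{Cor Linfty} and \ref{Cor Hor}, no bounded Lipschitz domain in $\R^3$ gives a counterexample there.
\end{rem}

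\begin{rem}
We do not claim that the order $\alpha$ is optimal, nor the range of $p$ when $d\ge4$.
The upper limit $r_\Omega$ comes only from the local regularity in Lemma \ref{Lem Local}.
Lemmas \ref{Lem Pressure} and \ref{Lem Weighted} are subject to no such restriction in any dimension.
\end{rem}

\section{Examples}\label{Sec Examples}

\subsection*{The Stokes evolution in three dimensions}
Let $\Omega\subset\R^3$ and $\frac32\le p<\infty$.
By Cauchy's inequalities, a bounded holomorphic function on any sector around $(0,\infty)$ lies in every $\Ha$.
So the realization $A_p$ of $A$ on $L^p_\sigma$ has a bounded $H^\infty$ calculus of every positive angle.
Also, $\{\lambda(\lambda+A_p)^{-1}:|\arg\lambda|\le\theta\}$ is $R$-bounded for every $\theta<\pi$.
In particular \eqref{Equ Resolvent} holds.
By Weis's theorem \cite{We}, the solution of $\partial_tu+A_pu=f$, $u(0)=0$, satisfies
\[
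\|\partial_tu\|_{L^s(\R_+;L^p_\sigma)}+\|A_pu\|_{L^s(\R_+;L^p_\sigma)}\lesssim\|f\|_{L^s(\R_+;L^p_\sigma)}\qquad(1<s<\infty).
\]
The results of \cite{Sh,KW,To} give these conclusions for $p$ in a neighbourhood of $[\frac32,3]$.

\subsection*{Higher dimensions}
For $d\ge4$ the same conclusions hold in a neighbourhood of $[\max(\frac32,\frac{2d}{d+3}),\frac{2d}{d-3}]$.
This interval is strictly larger than Shen's at both ends.
It contains Taylor's interval $[\frac32,3]$ whenever $d\le9$.

\subsection*{Riesz means of eigenfunction expansions}
Let $(e_k)$ be an orthonormal basis of $L^2_\sigma$ with $Ae_k=\mu_ke_k$, and let $p$ be as in Corollary \ref{Cor Hor}.
If $\nu>d|\frac1p-\frac12|$, then for all $f\in L^p_\sigma$
\[
\sum_{\mu_k<T}\Big(1-\frac{\mu_k}T\Big)^\nu\langle f,e_k\rangle e_k\longrightarrow f\quad\text{in }L^p\text{ as }T\to\infty .
\]
Indeed, $m(t)=(1-t)_+^\nu$ and $\tilde m(t)=(m(t)-1)/t$ belong to $\Ha$ for $\alpha<\nu+\frac12$.
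So the means $m(A/T)$ are uniformly bounded.
On the dense subspace $C^\infty_{c,\sigma}$ they converge, since there $m(A/T)f-f=T^{-1}\tilde m(A/T)(-\Delta f)$.

\section{Proofs of Lemmas \ref{Lem Pressure}, \ref{Lem Weighted} and \ref{Lem Local}}\label{Sec Proofs}

We begin with the estimate for the Neumann problem.

\begin{lem}\label{Lem Neumann}
Let $z\in\partial\Omega$ and $R,t>0$.
Let $\psi\in L^2(\Omega)$ be real, of mean zero, and zero outside $B(z,R)$.
Let $\phi\in H^1(\Omega)$ be real with
\begin{equation}\label{Equ Neumann}
\int_\Omega\nabla\phi\cdot\nabla\varphi=\int_\Omega\psi\varphi\qquad(\varphi\in H^1(\Omega)).
\end{equation}
Then
\[
\int_{\Omega\cap\{\delta<t\}}\Big(1+\frac{|y-z|}R\Big)^N|\nabla\phi|^2\,dy\lesssim tR\,\|\psi\|_2^2 .
\]
\end{lem}

\begin{proof}
We may assume $R\le\diam\Omega$.
By (G2), $\|\nabla\phi\|_2\lesssim R\|\psi\|_2$.
Next we show that
\begin{equation}\label{Equ Decay}
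\int_{\Omega\setminus B(z,S)}|\nabla\phi|^2\lesssim(R/S)^{d-2+2\gamma}R^2\|\psi\|_2^2\qquad(S\ge R).
\end{equation}
Only the case $R/c_0\le S\le\diam\Omega$ needs proof.
Let $F\in L^2$ vanish on $B(z,S)$, and let $\nabla\phi'$ be the orthogonal projection of $F$ onto $\nabla H^1(\Omega)$.
By (G3),
\[
\Big|\int_\Omega F\cdot\nabla\phi\Big|=\Big|\int_\Omega\psi\phi'\Big|\lesssim\|\psi\|_2R^{\frac d2}(R/S)^\gamma S^{1-\frac d2}\|F\|_2,
\]
and \eqref{Equ Decay} follows.

Now let $y\in\partial\Omega$ and $S\le c\diam\Omega$.
Here $c$ is so small that, in suitable coordinates, $\Omega$ coincides in $B(y,4S)$ with the region $\{x_d>g(x')\}$ above a Lipschitz graph.
We claim that
\begin{equation}\label{Equ Layer}
\int_{\Omega(y,S)\cap\{\delta<t\}}|\nabla\phi|^2\lesssim\frac tS\,X,\qquad X=\int_{\Omega(y,4S)}\big(|\nabla\phi|^2+S^2\psi^2\big).
\end{equation}
This is trivial if $t\gtrsim S$.
Otherwise $\Omega(y,S)\cap\{\delta<t\}$ lies in the strip $\Sigma=\{g(x')<x_d\le g(x')+\tau\}$, where $\tau\approx t$ and $\tau\le S$.
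Let $\phi_\tau=\phi(\cdot+\tau e_d)$, and let $\eta$ be a cutoff with $1_{B(y,S)}\le\eta\le1_{B(y,2S)}$ and $|\nabla\eta|\lesssim S^{-1}$.
We have $\|\phi_\tau-\phi\|_{L^2(\Omega(y,2S))}\le\tau X^{1/2}$.
So the choice $\varphi=\eta(\phi_\tau-\phi)$ in \eqref{Equ Neumann} gives
\[
\Big|\int_\Omega\eta\,\nabla\phi\cdot\nabla(\phi_\tau-\phi)\Big|=\Big|\int_\Omega(\eta\psi-\nabla\eta\cdot\nabla\phi)(\phi_\tau-\phi)\Big|\lesssim\frac\tau S\,X .
\]
On the other hand, convexity and a change of variables give
\[
2\int_\Omega\eta\,\nabla\phi\cdot\nabla(\phi_\tau-\phi)\le\int_\Omega\eta\big(|\nabla\phi_\tau|^2-|\nabla\phi|^2\big)\le-\int_\Sigma\eta|\nabla\phi|^2+C\frac\tau S\,X .
\]
These two inequalities prove \eqref{Equ Layer}.

Finally let $A_0=\Omega(z,4R)$ and $A_k=\Omega(z,2^{k+2}R)\setminus B(z,2^{k+1}R)$ for $k\ge1$.
If $A_k\ne\emptyset$, put $S=c'2^kR$ with a small constant $c'$.
For $t<S/2$ we cover $A_k\cap\{\delta<t\}$ by boundedly many balls $B(y,S)$ with $y\in\partial\Omega$.
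When $k\ge1$, the balls $B(y,4S)$ do not meet $B(z,2^kR)$.
Therefore \eqref{Equ Layer} and \eqref{Equ Decay} yield
\[
\int_{A_k\cap\{\delta<t\}}|\nabla\phi|^2\lesssim tR\,2^{-k(d-1+2\gamma)}\|\psi\|_2^2 .
\]
For $t\ge S/2$ this follows from \eqref{Equ Decay} alone.
Multiply by $2^{kN}$ and sum over $k$.
\end{proof}

In the next two proofs, $\chi=\min(1,(\delta-1)_+)$ on $\Omega$.

\begin{proof}[Proof of Lemma \ref{Lem Pressure}]
To prove \eqref{Equ Osc}, we may double $R$ and assume that $x=z\in\partial\Omega$.
By duality it suffices to show that
\[
\Big|\int_\Omega\Pi\psi\Big|\lesssim R^{\frac12}H(z,R)\,\|\psi\|_2
\]
for $\psi$ as in Lemma \ref{Lem Neumann}.
Let $\phi$ solve \eqref{Equ Neumann}.
We modify $\nabla\phi$ near the boundary so as to obtain a test field.

Take a smooth partition of unity $(\eta_i)$ subordinate to unit balls $B(y_i,1)$, with bounded overlap and bounded gradients.
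Put $\varphi_i=(1-\chi)\eta_i$, keeping only the indices for which this does not vanish on $\Omega$.
Then $\delta(y_i)<3$.
By \eqref{Equ Neumann}, the function $g_i=\nabla\varphi_i\cdot\nabla\phi-\varphi_i\psi$ has mean zero.
By (G2), $g_i=\dive b_i$ for some $b_i\in H^1_0(\Omega(y_i,C_0))$ with
\[
\|b_i\|_{H^1}\lesssim\|\nabla\phi\|_{L^2(\Omega(y_i,1))}+\|\psi\|_{L^2(\Omega(y_i,1))}.
\]
Since $\phi\in H^2_{\mathrm{loc}}(\Omega)$, the field $Y=\chi\nabla\phi+\sum_ib_i$ belongs to $H^1_0$.
It satisfies $\dive Y=-\psi$.

We insert $Y$ in \eqref{Equ Weak} and use two cancellations.
First, $f-\lambda u\in L^2_\sigma$ is orthogonal to $\nabla\phi$.
Second, $\int\nabla u:(\nabla Y)^T=\int\dive u\,\dive Y=0$.
Thus
\[
\int_\Omega\Pi\psi=\int_\Omega(f-\lambda u)\cdot(Y-\nabla\phi)-\int_\Omega\nabla u:\big(\nabla Y-(\nabla Y)^T\big).
\]
The second derivatives of $\phi$ cancel in $\nabla Y-(\nabla Y)^T$.
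So both $Y-\nabla\phi$ and $\nabla Y-(\nabla Y)^T$ vanish outside $\{\delta<C_0+3\}$, and they are bounded by a multiple of $|\nabla\phi|+\sum_i(|b_i|+|\nabla b_i|)$.
As $R\ge1$, the weight $(1+|y-z|/R)^N$ is comparable to a constant on each ball $B(y_i,C_0)$.
The Cauchy--Schwarz inequality with this weight and Lemma \ref{Lem Neumann} with $t=C_0+3$ now prove \eqref{Equ Osc}.

For the remaining assertions we write $H=H(x,R)$.
Given $1\le S\le8R$, let $(y_i)$ be a maximal $S$-separated subset of $\Omega(x,R)\cap\{\delta<S\}$.
By (G1), a ball of radius $S'\ge S$ contains $O((S'/S)^{d-1})$ of these points.
Distinguishing the cases $|y-x|\le2R$ and $|y-x|>2R$, we deduce that
\[
\sum_i\Big(1+\frac{|y-y_i|}S\Big)^{-N}\lesssim\Big(1+\frac{|y-x|}R\Big)^{-N}.
\]
Hence \eqref{Equ Osc} implies
\begin{equation}\label{Equ Net}
\sum_io_i\lesssim SH^2,\qquad\text{where }o_i=\inf_c\int_{\Omega(y_i,3S)}|\Pi-c|^2 .
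\end{equation}
With $S=t$, this and Caccioppoli's inequality for the harmonic function $\Pi$ give \eqref{Equ P2}.

Let $\Pi_S(y)$ be the mean of $\Pi$ over $\Omega(y,S)$.
By (G1), $\int_{\Omega(y_i,S)}|\Pi-\Pi_S|^2\lesssim o_i$, and $|\Pi_S-\Pi_{2S}|^2\lesssim S^{-d}o_i$ on $\Omega(y_i,S)$.
Put $Z=\Omega(x,R)\cap\{\delta<t\}$.
Since $|Z\cap B(y_i,S)|\lesssim tS^{d-1}$, we obtain from \eqref{Equ Net}
\[
\int_Z|\Pi-\Pi_t|^2\lesssim tH^2,\qquad\int_Z|\Pi_S-\Pi_{2S}|^2\lesssim tH^2\quad(t\le S\le8R).
\]
Let $c$ be the mean of $\Pi$ over $\Omega(x,9R)$, and choose $k$ with $2^kt\in(4R,8R]$.
By \eqref{Equ Osc}, $|\Pi_{2^kt}-c|^2\lesssim R^{1-d}H^2$ on $Z$, while $|Z|\lesssim tR^{d-1}$.
Adding these $O(\log(2R))$ differences in $L^2(Z)$ gives \eqref{Equ P1}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{Lem Weighted}]
Fix $0\le\eta\in C_c^\infty(B(0,2))$ with integral $1$, and put
\[
\eta_x=\eta\Big(\frac{\cdot-x}\rho\Big),\qquad w=\rho^{-d}\int_{\R^d}W(x)\eta_x\,dx .
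\]
Since $W$ is comparable to a constant on balls of radius $2\rho$, we have $w\approx W$ and $|\nabla w|\lesssim w/\rho$.
Let $a=\int w|u|^2$, $b=\int w|\nabla u|^2$ and $L=\log(2\rho)$.
The choice $Y=w\bar u$ in \eqref{Equ Weak} gives
\begin{equation}\label{Equ Energy}
\lambda a+b=\int_\Omega wf\cdot\bar u+\mathcal R,\qquad
\mathcal R=-\int_\Omega(\nabla w\cdot\nabla)u\cdot\bar u+\int_\Omega\Pi\,\bar u\cdot\nabla w .
\end{equation}
We shall show that, with a constant independent of $C_1$,
\begin{equation}\label{Equ Remainder}
|\mathcal R|\lesssim\rho^{-1}L^2(a+b)+I .
\end{equation}
If $\rho\ge\diam\Omega$, then $W$ is comparable to a constant on $\Omega$.
In that case we use this constant in place of $w$, and $\mathcal R=0$.
So let $\rho<\diam\Omega$.

\emph{Step 1: the pressure flux through one ball.}
The first term of $\mathcal R$ obeys \eqref{Equ Remainder}.
The second equals $\rho^{-d}\int W(x)J_x\,dx$, where $J_x=\int_\Omega\Pi\,\bar u\cdot\nabla\eta_x$.
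Fix $x$ with $\Omega(x,2\rho)\ne\emptyset$, and put $S=2\rho+\delta(x)$, so that $S\le4\diam\Omega$.
Apply Lemma \ref{Lem Pressure} to $\Omega(x,S)$, and write $H=H(x,S)$ and $L_x=\log(2S)$.
Since $\int\bar u\cdot\nabla\eta_x=0$, we may replace $\Pi$ by $\Pi-c$ in $J_x$.
Put $\Theta=\chi(\Pi-c)\nabla\eta_x$.
Using the equation $\lambda u=f+\Delta u-\nabla\Pi$ on the support of $\Theta$, we get
\[
J_x=\int_\Omega(1-\chi)(\Pi-c)\nabla\eta_x\cdot\bar u+\bar\lambda^{-1}\int_\Omega\big(\Theta\cdot\bar f-\nabla\Theta:\nabla\bar u-\Theta\cdot\nabla\bar\Pi\big).
\]
We apply \eqref{Equ P1} with $t=2$ and $t=2S$, and we sum \eqref{Equ P2} over dyadic $t\in[2,4S]$. This gives
\begin{gather*}
\|(1-\chi)(\Pi-c)\nabla\eta_x\|_2\lesssim\rho^{-1}L_xH,\qquad\|\Theta\|_2\lesssim\rho^{-1}S^{\frac12}L_xH,\\
\|\nabla\Theta\|_2\lesssim\big(\rho^{-1}+\rho^{-2}S^{\frac12}\big)L_xH .
\end{gather*}
On each dyadic layer $\{t/2\le\delta<t\}$, the powers of $t$ in \eqref{Equ P1} and \eqref{Equ P2} cancel.
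There are $O(L_x)$ layers, so $\int|\Theta||\nabla\Pi|\lesssim\rho^{-1}L_x^2H^2$.
Now $L_x\lesssim(S/\rho)L$ and $H^2\le(S/\rho)^NH(x,\rho)^2$.
Young's inequality therefore yields
\begin{equation}\label{Equ Flux}
|J_x|\lesssim\Big(\frac S\rho\Big)^{N+3}\frac{L^2}\rho H(x,\rho)^2+\int_{\Omega(x,2\rho)}\Big(\frac{|u|^2+|\nabla u|^2}\rho+|f|^2\Big).
\end{equation}

\emph{Step 2: integration in $x$.}
Multiply \eqref{Equ Flux} by $\rho^{-d}W(x)$ and integrate.
The last term contributes $\lesssim\rho^{-1}(a+b)+I$.
For the first term we use $(S/\rho)^{N+3}e^{-\delta(x)/\rho}\lesssim e^{-\delta(x)/(2\rho)}$ and the inequality
\begin{multline}\label{Equ Convolution}
\rho^{-d}\int_{\R^d}\Big(1+\frac{|x-z|}R\Big)^{-N}\Big(1+\frac{|x-y|}\rho\Big)^{-N}e^{-\delta(x)/(2\rho)}\,dx\\
\lesssim\Big(1+\frac{|y-z|}R\Big)^{-N}.
\end{multline}
To verify it, consider first the set where $|x-y|\le\frac12(R+|y-z|)$.
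There the first factor is $\lesssim(1+|y-z|/R)^{-N}$, and the rest is bounded by \eqref{Equ Volume}.
On the complement, the second factor is $\lesssim(\rho/R)^N(1+|y-z|/R)^{-N}$, and by \eqref{Equ Volume} the rest contributes $\lesssim(R/\rho)^{d-1}$.
As $N>d-1$ and $R\ge\rho$, this proves \eqref{Equ Convolution}.

On the layer $\{\delta<C_0+3\}$, the right hand side of \eqref{Equ Convolution} is comparable to $W(y)$.
So the first term of \eqref{Equ Flux} contributes $\lesssim\rho^{-1}L^2(a+b+I)$, and \eqref{Equ Remainder} is proved.

\emph{Step 3: absorption.}
We have $\rho^{-1}L^2\le C_1^{-1}(3+\log(2C_1))^2\eps$.
We fix $C_1$ so large that \eqref{Equ Remainder} becomes
\[
|\mathcal R|\le\tfrac\eps{10}(a+b)+CI .
\]
If $\eps'\ge\eps$ and $\lambda\in\Lambda_{\eps'}$, then \eqref{Equ Coercive} and \eqref{Equ Energy} give $\eps'(a+b)\lesssim(aI)^{1/2}+I$.
Hence
\begin{equation}\label{Equ Fixed}
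a+b\lesssim(\eps')^{-2}I .
\end{equation}

Next let $\lambda=-s-it$ with $\frac14\le s\le4$ and $10\eps\le t\le1$. Negative $t$ are treated symmetrically.
The real part of \eqref{Equ Energy} gives $a+b\le12a+CI$.
The imaginary part gives
\[
ta\le-\operatorname{Im}\int_\Omega wf\cdot\bar u+\tfrac t{100}(a+b)+CI .
\]
Together they imply
\[
\tfrac t2(a+b)\le-12\operatorname{Im}\int_\Omega wf\cdot\bar u+CI .
\]
We integrate this over $s\in[\frac14,4]$.
The field $u$ depends holomorphically on $\lambda$.
So $\int_{1/4}^4u\,ds$ equals the integral over the other three sides of the rectangle $[\frac14,4]\times[t,1]$.
At height $\tau\in[t,1]$ we have $\|u\|_{L^2(w)}\lesssim\tau^{-1}I^{1/2}$, by \eqref{Equ Segment} and \eqref{Equ Fixed}.
Consequently
\[
\int_{1/4}^4(a+b)\,ds\lesssim t^{-1}(1+|\log t|)\,I\lesssim\kappa(\eps)I .
\]

Finally, $v$ satisfies \eqref{Equ Energy} on $\R^d$, with the smooth weight $w$ and without the pressure term.
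Thus \eqref{Equ Remainder} is immediate for $v$, and Step 3 applies to it unchanged.
\end{proof}

\begin{proof}[Proof of Lemma \ref{Lem Local}]
We may assume $\Omega(x,1)\ne\emptyset$.
Let $O$ be the domain which (G2) associates with $\Omega(x,2)$.
Put $M=\|h\|_{L^2(O)}$, and let $c$ be the mean of $\Pi$ over $O$.
Testing \eqref{Equ Weak} with a solution of $\dive Y=\overline{\Pi-c}$ in $O$ gives $\|\Pi-c\|_{L^2(O)}\lesssim M$.

Let $\eta\in C_c^\infty(B(x,2))$ equal $1$ on $B(x,1)$, with bounded first and second derivatives.
The function $\nabla\eta\cdot u$ has mean zero, and its $L^q$ norm is $\lesssim M$ by Sobolev's inequality.
So it equals $\dive b$ for some $b\in W^{1,q}_0(O)$ with $\|\nabla b\|_q\lesssim M$.
Then $U=\eta u-b$ belongs to $V$ and solves
\begin{gather*}
-\Delta U+\nabla(\eta(\Pi-c))=g+\Delta b,\\
g=\eta(f-\lambda u)-2(\nabla\eta\cdot\nabla)u-u\Delta\eta+(\Pi-c)\nabla\eta .
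\end{gather*}
Here $g$ is supported in $B(x,2)$, and $\|g\|_2\lesssim M$.
The exponent $s$ given by $\frac1s=\frac1q+\frac1d$ lies in $(1,2)$.
By the Hardy--Littlewood--Sobolev inequality, $g=\dive F$ on $\R^d$ with $\|F\|_q\lesssim\|g\|_s\lesssim M$.
Proposition \ref{Prop Stationary} now gives $\|\nabla U\|_q\lesssim M$, and hence $\|\nabla(\eta u)\|_q\lesssim M$.
Since $\eta u$ is supported in $B(x,2)$, Sobolev's inequality gives $\|\eta u\|_r\lesssim M$ for $2\le r\le r_\Omega$.
\end{proof}

\end{document}
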